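# Every 2-random degree is complemented and is a minimal cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 2-random Turing degree has the complementation and meet properties, and that it is a minimal cover of a 2-random degree. All three properties therefore hold with measure one, which answers questions of Barmpalias, Day and Lewis-Pye. As a by-product we answer a question of Levin on chains of random reals.

## 1. Introduction

Let $\mathbf x$ be a Turing degree.

- It has the *meet property* if for every $\mathbf b<\mathbf x$ there is a nonzero $\mathbf c\le\mathbf x$ with $\mathbf b\wedge\mathbf c=\mathbf 0$.
- It has the *complementation property* if for every nonzero $\mathbf b<\mathbf x$ there is a nonzero $\mathbf c<\mathbf x$ with $\mathbf b\wedge\mathbf c=\mathbf 0$ and $\mathbf b\vee\mathbf c=\mathbf x$. Omitting the condition on the meet gives the *join property*.
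- It is a *minimal cover* of $\mathbf b<\mathbf x$ if no degree lies strictly between them.

**Previous results.** Posner [11] proved that $\mathbf 0'$ has the complementation property, and Greenberg, Montalbán and Shore [5] extended this to all generalized high degrees. Jockusch and Shore [6] proved that every degree above $\mathbf 0^{(\omega)}$ is a minimal cover. Kumabe proved that every 2-generic degree has the complementation property [7] and is a minimal cover [8]. All these classes have measure zero.

A real is *2-random* if it is Martin-Löf random relative to $\emptyset'$. Barmpalias and Lewis [3] showed that every 2-random degree *has* a strong minimal cover. Barmpalias, Day and Lewis-Pye [1] showed that every nonzero degree below a 2-random degree has the join property and bounds a 1-generic degree. They asked for the measure of the degrees with the complementation property and with the meet property [1, Question 6]. They also left open the measure of the degrees that *are* minimal covers. To my knowledge, none of these three measures was known.

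**New results.**

**Theorem A.** *Let $X$ be 2-random and let $B\le_T X$ be noncomputable. There is a noncomputable $C\le_T X$ such that $B\oplus D\equiv_T X$ for every noncomputable $D\le_T C$. Hence every 2-random degree has the complementation and meet properties, and the complements can be chosen 1-generic.*

Martin-Löf randomness does not suffice here, because low Martin-Löf random degrees fail the join property [9].

**Theorem B.** *Every 2-random degree $\mathbf x$ is a minimal cover of a 2-random degree $\mathbf b$ with $\mathbf b'=\mathbf x'$.*

For a real $A$, let $A_i$ be $A$ with the digits at positions divisible by $2^i$ deleted. Let $\mathcal I(A)$ be the Turing ideal generated by the $A_i$.

**Corollary C.** *Every class of measure one contains a chain $X_0<_TX_1<_T\cdots$ of 2-random reals, all with the same jump, each a minimal cover of the preceding one. The ideal generated by this chain is not $\mathcal I(A)$ for any 2-random $A$.*

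This answers Levin's Problem 1.2 in the list [2] negatively, and Problems 1.3 and 1.4(1) of that list positively.

**Method.** We start from an idea of Porter [10]. He confines a 2-random real to a $\Pi^0_1(\emptyset')$ class on which a given reduction is total and has an atomless image measure. He deduces that if $B$ is noncomputable and below a 2-random real, then $B\oplus\emptyset'$ computes a 2-random real.

In Section 3 we use the same atomless measure to extract random blocks from $B$, replacing the oracle $\emptyset'$ by advice computed from $X$. In Section 4 we send this advice through every noncomputable $D\le_T C$, using the extracted blocks as passwords. Theorem B needs a separate construction, which designs an image measure and then uses the same confinement step to reach every 2-random degree.

## 2. Preliminaries

We write $\lambda$ for Lebesgue measure, $\preceq$ for the prefix relation and $[\sigma]$ for a cylinder. For a functional $\Theta$ and a string $\tau$, the finite output $\Theta(\tau)$ is computable from $\tau$ and monotone in $\tau$.

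We use the following standard facts about a 2-random real $X$; see [4].

- **(F1)** If the classes $U_n$ are uniformly $\Sigma^0_1(\emptyset')$ and $\sum_n\lambda(U_n)<\infty$, then $X$ lies in only finitely many of them.
- **(F2)** $X$ lies in no null $\Pi^0_2$ class. In particular, it lies in no null $\Pi^0_1(\emptyset')$ class, and $X\not\le_T\emptyset'$.
- **(F3)** (Kučera) Every $\Pi^0_1(\emptyset')$ class of positive measure contains a tail of $X$.
- **(F4)** (Kautz) $X'\equiv_T X\oplus\emptyset'$.

The next lemma is the core of Porter's proof of [10, Theorem 2.1]. Part (a) goes back to Kurtz and Kautz.

**Lemma 2.1.** *Let $X$ be 2-random.*

*(a) Every $\Pi^0_2$ class containing $X$ has a $\Pi^0_1(\emptyset')$ subclass containing $X$.*

*(b) If $B\le_T X$ is noncomputable, there are a functional $\Phi$ with $\Phi(X)=B$ and a $\Pi^0_1(\emptyset')$ class $P\ni X$ such that $\Phi$ is total on $P$ and the image of $\lambda|_P$ under $\Phi$ is atomless.*

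*Proof.* (a) Write the class as $\bigcap_n U_n$ with the $U_n$ uniformly $\Sigma^0_1$. Using $\emptyset'$, find clopen sets $V_n\subseteq U_n$ with $\lambda(U_n\setminus V_n)\le 2^{-n}$. By (F1) there is $n_0$ such that $X\in V_n$ for all $n\ge n_0$. Choose $\sigma\prec X$ with $[\sigma]\subseteq\bigcap_{n<n_0}U_n$, and take $[\sigma]\cap\bigcap_{n\ge n_0}V_n$.

(b) By a lemma of [1], quoted as [10, Lemma 2.2], we have $B=\Phi(X)$ for a functional $\Phi$ with no computable real in its range. Apply (a) to the domain of $\Phi$. By Sacks's theorem, a real whose $\Phi$-preimage has positive measure is computable. So there are no atoms. ∎

## 3. Extracting random blocks from $B$

Fix a computable sequence $(k_l)$ of positive integers. For $c\in\omega$, the *$c$-parsing* of a real is its decomposition
$$v_0w_0v_1w_1\cdots,\qquad |v_l|=l+c+3,\quad |w_l|=k_l .$$

**Proposition 3.1.** *Let $X$ be 2-random and let $B\le_T X$ be noncomputable. There are $c$ and a 2-random $R\equiv_T X$ such that, in the $c$-parsing of $R$, a partial $B$-computable function maps $v_0w_0\cdots v_{l-1}w_{l-1}v_l$ to $w_l$ for every $l$.*

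*Proof.* Take $\Phi$ and $P$ from Lemma 2.1(b). Uniformly in $c$, we enumerate clopen *cells* $K_r$ for some of the strings $r=v_0w_0\cdots v_{l-1}w_{l-1}$. We call $l$ the *level* of $K_r$. The cell $K_r$ will have measure $2^{-|r|}$ and will lie in one cylinder of length $l$. The cell of level $0$ is $2^\omega$.

Suppose that $K_r$, of level $l$, has been enumerated. Put $a_r=2^{-|r|-l-c-3}$. Treat the strings $v$ of length $l+c+3$ one after another. For each, search for a number $m$, a map $g\colon 2^m\to2^{k_l}$ and clopen sets $K_{rvw}$, for $w\in 2^{k_l}$, such that:

1. each $K_{rvw}$ has measure $a_r2^{-k_l}$ and lies in one cylinder of length $l+1$;
2. each $K_{rvw}$ is contained in $K_r$ and is disjoint from the children of $K_r$ already enumerated;
3. on every oracle in $K_{rvw}$, the output of $\Phi$ extends some $\tau\in2^m$ with $g(\tau)=w$.

By compactness this is a $\Sigma^0_1$ search. If it succeeds, enumerate these cells, which are disjoint by (3). Record $(m,g)$ under the name $rv$, and go on to the next $v$.

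Let $Q_r$ be the part of $K_r$ that is never assigned to a child. It is clopen, and $\emptyset'$ computes it from $r$. We claim that
$$\lambda(Q_r\cap P)\le 2a_r. \tag{1}$$
If all searches succeed, then $Q_r$ is empty. So suppose that one search never ends and that (1) fails. Then $\lambda(Q_r\cap P\cap[\sigma])>a_r$ for some $\sigma$ of length $l+1$.

Restrict $\lambda$ to this set and take its image under $\Phi$. The image is atomless, so the largest mass of a cylinder of length $m$ tends to $0$ as $m\to\infty$. For large $m$ we can therefore divide $2^m$ into $2^{k_l}$ classes, each of mass greater than $a_r2^{-k_l}$. Let $g$ name the classes. For each $w$, the oracles in $Q_r\cap[\sigma]$ whose output extends a member of $g^{-1}(w)$ form an open set of measure greater than $a_r2^{-k_l}$. This set has a clopen subset of measure exactly $a_r2^{-k_l}$. So the search succeeds, a contradiction.

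By (1), $\emptyset'$ can find a clopen $P_r\supseteq P$ with $\lambda(Q_r\cap P_r)<4a_r$. The union of the sets $Q_r\cap P_r$ over all cells is $\Sigma^0_1(\emptyset')$ uniformly in $c$. Its measure is at most $\sum_l2^{-l-c-1}=2^{-c}$. Fix $c$ such that $X$ is outside this union. As $X\in P$, it lies in no $Q_r$, so it lies in exactly one cell of each level. Let $R$ be the union of the names of these cells.

Searching through the cells shows that $R\le_T X$. The cell of level $l$ determines $X{\restriction}l$, so $X\le_T R$. For any string $\rho$, the $\Sigma^0_1$ class $\bigcup_{r\succeq\rho}K_r$ has measure at most $2^{-|\rho|}$, and it contains $X$ if $\rho\prec R$. A $\emptyset'$-test capturing $R$ would thus give one capturing $X$. So $R$ is 2-random.

Finally, given $rv_l$, wait for the pair $(m,g)$ recorded under this name and output $g(B{\restriction}m)$. By (3) this is $w_l$. ∎

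## 4. Sending the advice

Number the pairs $(j,l)$ with $j\le l$ by $e=e(j,l)=l(l+1)/2+j$. From now on let
$$k_l=1+\sum_{j\le l}3e(j,l).$$
We read $w_l$ as one *password* $p_e$ of length $3e$ for each $e=e(j,l)$ with $j\le l$, followed by one spare bit.

**Proposition 4.1.** *Let $R$ be 2-random, with $c$-parsing $v_0w_0v_1w_1\cdots$. There is a noncomputable $C\le_T R$ with the following property. For every noncomputable $D\le_T C$, a partial $D$-computable function maps $(l,w_l)$ to $v_{l+1}$ for all but finitely many $l$.*

We write the message $(p_e,v_{l+1})$ into the $j$th reduction of $C$. While searching for splittings we suspend a small set of oracles, as in the arguments of Martin and Kurtz (see [1]) and the "fireworks" of [12]. The new point is that oracles are served in a bounded number of batches. This limits the number of false messages that $D$ can contain, so a password can identify the true one.

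*Proof.* List the functionals as $(\Theta_j)$, with $\Theta_0$ the identity. Fix a parameter $d$. We give one computable construction for all oracles $Y$, each read in its $c$-parsing.

Cut the sequence of spare bits of $Y$ into disjoint blocks indexed by pairs $(e,t)$, where block $(e,t)$ has length $e+d+1$. Say that *coin $(e,t)$ is heads* if this block consists of zeros. This has probability $q_e=2^{-e-d-1}$. Put $\eta_e=2^{-e}q_e$.

For $e=e(j,l)$, the *message* of $Y$ is $M_e(Y)=(p_e(Y),v_{l+1}(Y))$. It ranges over a finite set $\mathcal M_e$.

**Construction.** At the start of stage $s$, each $Y$ has a string $C_s(Y)$, initially empty, and has been *served* by finitely many modules $e$, initially none. These data depend on finitely many bits of $Y$ and are given by a finite table. Module $e$ also has three items that do not depend on $Y$:

- a number $t_e$, initially $e$;
- a number $\ell_e$, initially $0$;
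- a list of *codebooks*, initially empty.

At stage $s$, the oracle $Y$ is *owned* by the least $e\le s$, if there is one, such that $e$ has not served $Y$ and coin $(e,t_e)$ of $Y$ is heads.

For $e=e(j,l)\le s$, let $S_e$ be the finite set of strings $C_s(Y)$ with $Y$ owned by $e$. Put $N_e=|S_e|\,|\mathcal M_e|$. A string $\sigma$ is *ready for $e$* if it has $N_e$ proper extensions of length at most $s$ whose $\Theta_j$-outputs are pairwise incomparable, are longer than $\ell_e$, and agree on their first $\ell_e$ bits. Module $e$ *requires attention* if
$$\lambda\{Y: Y\text{ is owned by }e\text{ and }C_s(Y)\text{ is ready for }e\}\ge\eta_e .$$

The least such $e$, if there is one, acts as follows. For each ready $\sigma\in S_e$, fix a family of extensions witnessing readiness. For each $M\in\mathcal M_e$, choose $\tau_{\sigma,M}$ from this family, in such a way that all the strings $\Theta_j(\tau_{\sigma,M})$ are pairwise incomparable.

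This is possible because at most $N$ antichains, each of size at least $N$, have pairwise incomparable representatives. Indeed, take a longest string in their union as the representative of one antichain containing it. Every other antichain has at most one member comparable with this string. Delete those members and continue by induction.

The new codebook consists of the strings $\Theta_j(\tau_{\sigma,M})$, each labelled by its $M$. Let $\ell_e$ be the greatest length in it. If $Y$ is owned by $e$ and $\sigma=C_s(Y)$ is ready, put
$$C_{s+1}(Y)=\tau_{\sigma,M_e(Y)}$$
and declare $Y$ served by $e$. Set $t_{e'}=s+1$ for $e\le e'\le s$. Everything else is unchanged.

The construction has two immediate independence properties.

- **(I1)** The history of $Y$ before stage $s$, including $C_s(Y)$, does not depend on its coins $(e,t)$ with $t\ge s$.
- **(I2)** Whether $e$ serves $Y$ at stage $s$, and in that case the string $C_s(Y)$, do not depend on $p_e(Y)$. This password is first read when $e$ serves $Y$.

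**Three small classes.** Each action of $e$ serves a new set of measure at least $\eta_e$, so $e$ acts at most $1/\eta_e$ times. Hence $t_e$ has a final value $s_e$, which $\emptyset'$ can compute. From stage $s_e$ on, no module $e'\le e$ acts, and the sets owned by these modules are constant. Only the owner of $Y$ can change $C_s(Y)$, so $S_e$, $N_e$ and $\ell_e$ are also constant from then on. Call a string *eventually ready for $e$* if it is ready at all large stages. Given the final parameters, this is a $\Sigma^0_1$ condition.

First, let $O_e$ be the set finally owned by $e$. Then $\lambda(O_e)\le q_e$.

Second, let $E_e$ consist of those $Y$ that, at stage $s_e$, are not served by $e$, are not owned by any $e'<e$, and have $C_{s_e}(Y)$ eventually ready for $e$. By (I1), $E_e$ is independent of coin $(e,s_e)$. The part of $E_e$ on which this coin is heads is owned by $e$ forever. It has measure less than $\eta_e$, since otherwise $e$ would require attention at a late stage. Hence
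$$\lambda(E_e)<\eta_e/q_e=2^{-e}.$$

Third, let $F_e$ consist of those $Y$ that are served by $e$ at some stage $s$ and for which an *earlier* codebook of $e$ contains a prefix of $\Theta_j(C_{s+1}(Y))$ whose label has password $p_e(Y)$.

To bound $\lambda(F_e)$, condition on $e$ serving $Y$ at stage $s$ with $C_s(Y)=\sigma$. By (I2), $p_e(Y)$ is still uniformly distributed. Let $\ell$ be the value of $\ell_e$ at the start of stage $s$. Strings in earlier codebooks have length at most $\ell$, and the first $\ell$ bits of $\Theta_j(\tau_{\sigma,M})$ do not depend on $M$. Each codebook is an antichain. So $Y\in F_e$ only if $p_e(Y)$ belongs to a fixed list of at most $1/\eta_e$ passwords. Thus
$$\lambda(F_e)\le 2^{-3e}/\eta_e=2^{d+1-e}.$$

**Verification.** These three classes are $\Sigma^0_1(\emptyset')$ uniformly in $e$ and $d$. Since $\lambda(\bigcup_eO_e)\le2^{-d}$, we can fix $d$ with $R\notin\bigcup_eO_e$. By (F1), $R\notin E_e\cup F_e$ for all large $e$. It follows that, for all large $e$,
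$$\text{if $C_{s_e}(R)$ is eventually ready for $e$, then $e$ serves $R$.}\tag{2}$$

Let $C=\bigcup_sC_s(R)$. Every string is eventually ready for $e(0,l)$. So $R$ is served infinitely often, $C$ is infinite, and $C\le_T R$.

Suppose that $D=\Theta_j(C)$ is total and noncomputable. Every prefix of $C$ has an extension whose $\Theta_j$-output is not a prefix of $D$, since otherwise a search would compute $D$. Applying this to longer and longer prefixes of $C$ gives arbitrarily many outputs that branch off $D$ at distinct, arbitrarily late positions. So every prefix of $C$ is eventually ready for each $e(j,l)$. By (2), $e(j,l)$ serves $R$ for all large $l$.

Given $l\geq j$ and $w_l$, read off $p_e$ for $e=e(j,l)$. Examine the codebooks of $e$ in order until one contains a prefix of $D$ with a label of the form $(p_e,v)$, and output $v$. For large $l$, the codebook that served $R$ contains such a prefix, labelled $(p_e,v_{l+1})$. It contains no other prefix of $D$. No earlier codebook gives a match, because $R\notin F_e$. So the output is $v_{l+1}$.

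The same decoding works for $j=0$ and $D=C$, without assuming that $C$ is noncomputable. If $C$ were computable, a partial computable function would predict $v_{l+1}$ from $(l,w_l)$ for all large $l$. This would put $R$ in a null $\Pi^0_2$ class. So $C$ is noncomputable. ∎

**Proof of Theorem A.** Take $R$ from Proposition 3.1 and then $C$ from Proposition 4.1. Let $D\le_T C$ be noncomputable. Start with a sufficiently long prefix $v_0w_0\cdots v_lw_l$ of $R$. Use $D$ to find $v_{l+1}$, use $B$ to find $w_{l+1}$, and repeat. This gives
$$X\equiv_T R\le_T B\oplus D\le_T X.$$

Now suppose $B<_TX$. A noncomputable $D$ below both $B$ and $C$ would give $B\equiv_T B\oplus D\equiv_T X$. So the degrees of $B$ and $C$ have meet $\mathbf 0$ and join $\deg(X)$. Since $B$ is noncomputable, it follows that $C<_TX$. This proves complementation. The meet property follows, as its case $\mathbf b=\mathbf 0$ is trivial.

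Any noncomputable set below $C$ can replace $C$. By the theorem of [1] quoted in the introduction, one such set is 1-generic. ∎

## 5. A randomized construction of a minimal cover

We adapt the full approximation method for minimal degrees, due to Yates [13]. Here the approximation may change only by a lottery, and the odds are chosen so that the weights on the candidate strings form a martingale.

Each stage $s\ge1$ ends with a lottery that has finitely many outcomes. In this section, $B$ is the sequence of outcomes.

For a binary string $\sigma$ of length $s$, let $\Psi_e(\sigma)$ be the output of the $e$th two-oracle functional after $s$ steps with oracles $B{\restriction}(s-1)$ and $\sigma$. Let $\Gamma_{i,s}$ be the output of the $i$th functional $\Gamma_i$ after $s$ steps with oracle $B{\restriction}(s-1)$. Both are known at the start of stage $s$. Two strings *$e$-split* if their $\Psi_e$-outputs are incomparable.

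### The construction

We use a tree of strategies. A node of length $2e$ is an *M-node* for $\Psi_e$, with outcomes
$$\mathsf{split}<\mathsf{renew}<\mathsf{wait}.$$
A node of length $2i+1$ is an *N-node* for $\Gamma_i$, with one outcome. "Left" and "right" compare incomparable nodes at their first difference. Fix computable positive rationals $\varepsilon_\alpha$ such that $\sum_\alpha\varepsilon_\alpha\le1/4$ and $\varepsilon_\beta<\varepsilon_\alpha$ whenever $\alpha\prec\beta$.

The state after stage $s$ consists of:

- a *leader* $L_s\in2^s$;
- for finitely many nodes $\alpha$, a *claim* of weight $\varepsilon_\alpha$ on a string $\rho_\alpha\in2^s$, together with a *core* $\kappa_\alpha\preceq\rho_\alpha$;
- a number $n_\alpha$ for each M-node $\alpha$.

Initially the leader is empty, there are no claims, and every $n_\alpha$ is $0$.

At stage $s$, append $0$ to the leader and to all claimed strings. Call the result the *padded state*, and call its leader $L$.

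We modify a copy of this state, the *proposal*, by walking along the tree from the root. The walk carries a string called the *offer*, which is initially $L$ with its last bit changed to $1$. It stops when it reaches a node of length $s$ or when an N-node acts. The nodes it reaches are *visited*.

**At an M-node $\alpha$ for $\Psi_e$.** Call $\alpha$ *current* if it has a claim and $\rho_\alpha{\restriction}n_\alpha=L{\restriction}n_\alpha$. Use the first case that applies.

1. Suppose $\alpha$ is current, and $\rho_\alpha$ and $L$ $e$-split. Make $\rho_\alpha$ the offer and delete the claim of $\alpha$. For every $\beta\succeq\alpha^\frown\mathsf{split}$ having a claim with $\rho_\beta{\restriction}n_\alpha=L{\restriction}n_\alpha$, *redirect* that claim: set $\rho_\beta=L$ and keep its core. Then set $n_\alpha=s$ and take outcome $\mathsf{split}$.
2. Suppose $\alpha$ is current and $\Psi_e(L)\preceq\Psi_e(\kappa_\alpha)$. Take outcome $\mathsf{wait}$.
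3. Otherwise, give $\alpha$ a new claim with $\rho_\alpha=\kappa_\alpha=L$, replacing any old one. Take outcome $\mathsf{renew}$.

**At an N-node $\gamma$ for $\Gamma_i$.** If $\gamma$ has no claim, it *acts* by creating a claim whose string and core both equal the offer. If it has a claim and $L{\restriction}|\kappa_\gamma|\preceq\Gamma_{i,s}$, it *acts* by deleting the claim. Otherwise the walk continues.

When the walk stops, delete the claims of all nodes to the right of its last node. This completes the proposal.

**The lottery.** Let $F$ be the set of strings other than $L$ that are claimed in the padded state. For $\rho\in F$, let $d(\rho)$ be the weight claimed on $\rho$ in the padded state minus the weight claimed on it in the proposal.

Then $d(\rho)\ge0$. Indeed, $\rho$ can gain only one claim, made by an N-node $\gamma$ taking the offer. In that case it has lost the heavier claim of an M-node $\alpha\prec\gamma$.

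Let $f\ge3/4$ be $1$ minus the total weight of the claims in the padded state. Put $h=f+\sum_{\rho\in F}d(\rho)$, so $h\le1$.

- With probability $f/h\ge3/4$, the stage is *accepted*. The new state is the proposal, with leader $L$.
- With probability $d(\rho)/h\ge d(\rho)$, we *switch to $\rho$*. The proposal is discarded, and the new state is the padded state with its leader changed to $\rho$.

Outcomes of probability zero are omitted. This defines a computable distribution $\pi$ for $B$, and the whole run is computable from $B$.

The offer always differs from $L$. Also, redirection preserves the condition $\kappa_\beta\preceq\rho_\beta$. The claim of $\beta$ was created at an earlier accepted stage visiting $\alpha^\frown\mathsf{split}$, so $|\kappa_\beta|\le n_\alpha$.

### The martingale

Define a probability distribution $m_s$ on $2^s$ by putting the weight of each claim on its string and all remaining weight on $L_s$. Thus $m_s(L_s)\ge3/4$. For $|\sigma|\le s$, write $m_s(\sigma)$ for the total mass of the extensions of $\sigma$.

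**Lemma 5.1.** *For each $\sigma$, the sequence $(m_s(\sigma))_{s\ge|\sigma|}$ is a martingale. Given any history through stage $s$, with probability at least $2/3$ all later leaders extend $L_s$.*

*Proof.* Let $\sigma\in2^{s-1}$ differ from $L_{s-1}$. If $\sigma$ is unclaimed, then $m_{s-1}(\sigma)=m_s(\sigma)=0$. Otherwise $\rho=\sigma0$ belongs to $F$. The difference $m_s(\sigma)-m_{s-1}(\sigma)$ is then $-d(\rho)$ on acceptance, $f$ on a switch to $\rho$, and $0$ in all other cases. Its expectation is $0$. The same follows for $L_{s-1}$ because the total mass is $1$, and for shorter strings by summation.

The nonnegative martingale $(1-m_t(L_s))_{t\ge s}$ starts at a value at most $1/4$. It is at least $3/4$ whenever $L_t\not\succeq L_s$. By the maximal inequality, the probability that this ever happens is at most $1/3$. ∎

Call $B$ *good* if the following hold.

- **(G1)** The leaders converge bitwise to a real $Z=Z(B)$.
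- **(G2)** A node visited infinitely often is visited at infinitely many accepted stages. An N-node that acts infinitely often acts at infinitely many accepted stages.
- **(G3)** If only finitely many walks go left of an N-node $\gamma$, then $\gamma$ creates a claim at only finitely many accepted stages.

**Lemma 5.2.** *The sequences that are not good are covered by countably many $\pi$-null $\Pi^0_2$ classes.*

*Proof.* For (G1), fix $n$. After each change of $L_s{\restriction}n$, the probability of another change is at most $1/3$. So having infinitely many changes is a null $\Pi^0_2$ event.

For (G2), fix a node and a stage $s_0$. The walk is determined before the lottery, and acceptance has probability at least $3/4$. So having infinitely many visits, or actions, with none accepted after $s_0$ is a null $\Pi^0_2$ event.

For (G3), fix $\gamma$, an N-node for $\Gamma_i$, and fix $s_0$. Call $s>s_0$ a *creation* if it is accepted, $\gamma$ creates a claim at $s$, and no walk in $(s_0,s]$ goes left of $\gamma$. We show that, given a history ending in a creation $s$, it is the last creation with probability at least $\frac49\varepsilon_\gamma$. Having infinitely many creations is then a null $\Pi^0_2$ event.

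The new core $\kappa$ has length $s$ and differs from $L_s$. Let $t$ be the first later stage at which $\gamma$ acts or the walk goes left of $\gamma$. With probability at least $2/3$, either $t$ does not exist or $L_{t-1}\succeq L_s$. If $t$ does not exist, or the walk at $t$ goes left of $\gamma$, there is no further creation.

It remains to consider a history through stage $t-1$ for which $L_{t-1}\succeq L_s$ and $\gamma$ proposes a deletion at $t$. Then $L_s\preceq\Gamma_{i,t}$. The string $\rho_\gamma$ extends $\kappa$, so it is not the leader. No N-node creates a claim in this proposal, so $d(\rho_\gamma)\ge\varepsilon_\gamma$.

Hence, with probability at least $\frac23\varepsilon_\gamma$, we switch to $\rho_\gamma$ and all later leaders extend $\kappa$. In that event $\gamma$ keeps its claim and does not act again unless a walk first goes to its left. So there is no further creation. ∎

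### Minimality

**Proposition 5.3.** *If $B$ is good, then $\deg(B\oplus Z)$ is a minimal cover of $\deg(B)$.*

*Proof.* We define the *true path* inductively, so that each of its nodes is visited infinitely often and only finitely many walks go to its left. At an M-node, follow the leftmost outcome that is taken infinitely often.

At an N-node $\gamma$ on the path, the accepted actions eventually alternate between creating and deleting a claim. By (G3) there are only finitely many of them. By (G2), $\gamma$ acts only finitely often, so the path continues through its child.

Such a node $\gamma$, working for $\Gamma_i$, eventually has a claim with a fixed core. If $\Gamma_i(B)=Z$, it would act at every sufficiently late visit. Hence $Z\not\le_T B$.

Now let $A=\bigcup_n\Psi_e(Z{\restriction}n)$ be infinite. It suffices to show that $A\le_T B$ or $Z\le_T A\oplus B$. Let $\alpha$ be the M-node for $\Psi_e$ on the true path, and let $\alpha^+$ be its successor on that path. Choose $s_0>|\alpha^+|$ such that, after $s_0$, no walk goes left of $\alpha^+$ and no N-node $\gamma\prec\alpha$ acts.

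**Case 1: $\alpha^+=\alpha^\frown\mathsf{wait}$.** The core $\kappa_\alpha$ is eventually fixed, and $\Psi_e(L)\preceq\Psi_e(\kappa_\alpha)$ at infinitely many stages. The leaders converge to $Z$, so $A$ is finite. This case is impossible.

**Case 2: $\alpha^+=\alpha^\frown\mathsf{renew}$.** After $s_0$ the number $n_\alpha$ is constant. Increase $s_0$ so that the first $n_\alpha$ bits of the leader have settled. Let $t_1<t_2<\cdots$ be the accepted stages after $s_0$ that visit $\alpha^+$.

When $\alpha$ is reached at stage $t_{k+1}$, its core is $L_{t_k}$, so it is current. It does not split, so $\Psi_e(L_{t_{k+1}})$ is comparable with $\Psi_e(\rho_\alpha)$, and hence with $\Psi_e(L_{t_k})$. It does not wait, so $\Psi_e(L_{t_{k+1}})$ properly extends $\Psi_e(L_{t_k})$. The union of this $B$-computable chain extends every $\Psi_e(Z{\restriction}n)$. Thus $A\le_T B$.

**Case 3: $\alpha^+=\alpha^\frown\mathsf{split}$.** Let $s_1<s_2<\cdots$ be the accepted stages after $s_0$ that visit $\alpha^+$. Consider the moment in stage $s_k$ just after $\alpha$ has been processed. Let $S_k\subseteq2^{s_k}$ consist of the leader, the offer, and the strings claimed by nodes extending $\alpha^+$ at that moment. The sequence $(S_k)$ is $B$-computable.

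Call a node *dormant* if it is one of the following:

- a node to the left of $\alpha$;
- an N-node $\gamma\prec\alpha$;
- an M-node $\beta$ with $\beta^\frown\mathsf{wait}\preceq\alpha$.

By the choice of $s_0$, no later proposal deletes, replaces or offers the claim of a dormant node. Such a claim can be redirected only by a node $\beta$ with $\beta^\frown\mathsf{split}\preceq\alpha$.

*Claim 1. From the end of stage $s_k$ on, the leader and all strings claimed by nondormant nodes extend members of $S_k$. This also holds within proposals.*

Consider the end of stage $s_k$. Nodes to the right of $\alpha^+$ have no claims, and neither do nodes $\beta$ with $\beta^\frown\mathsf{split}\preceq\alpha^+$. Nodes $\beta$ with $\beta^\frown\mathsf{renew}\preceq\alpha$ claim the leader. Nodes extending $\alpha^+$ claim members of $S_k$, because the rest of the walk uses only those strings. This covers all nondormant nodes.

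At a later stage, padding preserves the property. The initial offer agrees with $L$ on its first $s_k$ bits, and all other offers come from nondormant claims. New and redirected claims lie on $L$ or on an offer. So the proposal has the property.

Suppose that we switch to $\rho$. Then the proposal removed some claim from $\rho$. If that claim was nondormant, $\rho$ extends a member of $S_k$. If it was dormant, it was redirected by some $\beta$ with $\beta^\frown\mathsf{split}\preceq\alpha$. Since $n_\beta\ge s_k$, we have $\rho{\restriction}s_k=L{\restriction}s_k\in S_k$. This proves Claim 1. In particular, $Z{\restriction}s_k\in S_k$.

*Claim 2. Any two distinct members of $S_k$ that agree on their first $s_1$ bits $e$-split.*

This is vacuous for $k=1$. Let $\sigma,\tau\in S_{k+1}$ be distinct and agree on their first $s_1$ bits. By Claim 1, their restrictions to $s_k$ belong to $S_k$. If these restrictions differ, we are done by induction. So assume that $\sigma{\restriction}s_k=\tau{\restriction}s_k$.

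Let $L$ be the leader at stage $s_{k+1}$. When $\alpha$ is reached at this stage, $n_\alpha=s_k$. Suppose first that $\sigma{\restriction}s_k=L{\restriction}s_k$. After the redirections made by $\alpha$, the only members of $S_{k+1}$ with this restriction are $L$ and the offer. These two strings $e$-split.

Otherwise, $\sigma$ and $\tau$ are both claimed by nodes extending $\alpha^+$. These two claims existed at the end of stage $s_k$. Since then they have been changed only by padding, and by redirections made by nodes $\beta$ with $\beta^\frown\mathsf{split}\preceq\alpha$. Each such operation preserves the first $s_k$ bits, and it treats the two claims alike if their strings are equal. So their strings were equal at the end of stage $s_k$ and are still equal. This contradicts $\sigma\ne\tau$ and proves Claim 2.

By the two claims, $Z{\restriction}s_k$ is the unique $\sigma\in S_k$ that extends $Z{\restriction}s_1$ and satisfies $\Psi_e(\sigma)\prec A$. Hence $Z\le_T A\oplus B$. ∎

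## 6. Passing to 2-random degrees

For a history $b$ of length $s$ and $\sigma\in2^s$, put
$$\nu(b,\sigma)=\pi(b)\,m_s(\sigma),$$
where $m_s$ is computed along $b$. By Lemma 5.1 these rational numbers are consistent. They define a computable probability measure $\nu$ on pairs $(B,Y)$, with first marginal $\pi$.

Let $G$ be the $\Pi^0_2$ class of pairs such that $Y{\restriction}s=L_s$ for infinitely many $s$. Since $m_s(L_s)\ge3/4$ always holds, the reverse Fatou inequality gives
$$\nu\{(B,Y)\in G: b\prec B\}\ge\tfrac34\pi(b)\tag{3}$$
for every history $b$. If $(B,Y)\in G$ and $B$ is good, then $Y=Z(B)$.

We use the interval coding of Levin and Kautz (see [4]). Computably assign to each $(b,\sigma)$ of positive measure a closed rational interval of length $\nu(b,\sigma)$. Do this so that the intervals of each level subdivide those of the previous level, starting from $[0,1]$.

Identify reals with their binary expansions. Every irrational $X$ determines a pair $\Lambda(X)\le_T X$, and $\Lambda$ maps $\lambda$ to $\nu$. The intervals along a noncomputable pair shrink to a point, since otherwise their intersection would contain a computable irrational. Hence $X\equiv_T\Lambda(X)$ whenever $\Lambda(X)$ is noncomputable. Let $\Lambda_0$ be the analogous coding for $\pi$.

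**Proof of Theorem B.** By (3), the $\Pi^0_2$ class $\Lambda^{-1}(G)$ has positive measure, so it contains a 2-random real. By Lemma 2.1(a) and (F2), it has a $\Pi^0_1(\emptyset')$ subclass of positive measure. By (F3), the given degree $\mathbf x$ therefore contains a 2-random $X$ with $\Lambda(X)=(B,Y)\in G$.

By Lemma 5.2 and (F2), $B$ is good. So $Y=Z(B)$, and $Y\not\le_T B$. Thus $X\equiv_T B\oplus Z(B)$, and Proposition 5.3 shows that $\mathbf x$ is a minimal cover of $\mathbf b=\deg(B)$.

The limit lemma gives $X\le_T B'$. By (F4), $X'\equiv_T X\oplus\emptyset'\le_T B'$, so $\mathbf x'=\mathbf b'$. Also $B$ is noncomputable, since $X\not\le_T\emptyset'$.

The $\pi$-intervals along $B$ therefore shrink to a real $X^*\le_T B$. For an open $U\subseteq[0,1]$, the histories whose intervals lie inside $U$ generate a set of $\pi$-measure at most $\lambda(U)$. A $\emptyset'$-test capturing $X^*$ would thus give a $\emptyset'$-test for $\pi$ capturing $B$, and then one for $\lambda$ capturing $X$. So $X^*$ is 2-random. In particular it is irrational, and $B=\Lambda_0(X^*)\equiv_T X^*$. ∎

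**Proof of Corollary C.** Inequality (3) extends from cylinders to Borel sets of sequences $B$. Hence the distribution of $(B,Z(B))$ under $\pi$ is at most $\frac43\nu$.

For almost every $X$, put $B=\Lambda_0(X)$, and let $T(X)$ be the point to which the intervals along the noncomputable pair $(B,Z(B))$ shrink. The preceding bound shows that $T^{-1}$ takes null sets to null sets.

In particular, for almost every $X$ the real $T(X)$ is 2-random, and $T(X)\equiv_T B\oplus Z(B)\le_T B'$. Then $B$ is noncomputable, so $B\equiv_T X$. Thus $T(X)$ is a minimal cover of $X$, and it has the same jump by (F4).

Given a class of measure one, it follows that for almost every $X$ the reals $X_n=T^n(X)$ all belong to the class and form a chain of the required kind.

Suppose that this chain generates $\mathcal I(A)$ for a 2-random $A$. Choose $i$ with $X_0\le_T A_i$, and then $n$ with $A_{i+1}\le_T X_n$. Then
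$$A_{i+1}\le_T X_n\le_T X_0'\equiv_T X_0\oplus\emptyset'\le_T A_i\oplus\emptyset'.$$
But by van Lambalgen's theorem relative to $\emptyset'$ (see [4]), the digits present in $A_{i+1}$ and absent from $A_i$ form a sequence that is random relative to $A_i\oplus\emptyset'$. This is a contradiction. ∎
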